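\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\DHR}{DHR}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

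\title{Anyons and the chiral central charge classify rational quasi-local algebras after tracial stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bunner and Jones showed that fusion spin chains with infinite-dimensional ancilla are classified by their bulk topological order. We extend this classification to chiral boundary algebras, after allowing the ancilla to include infinitely many maximally mixed qubits. We show that invertible quasi-local algebras on the line are then classified by one real number, the chiral central charge. We deduce that rational quasi-local algebras, a class containing fusion spin chains and completely rational conformal nets, are classified by a unitary modular tensor category together with a real number, and that every such pair occurs. The main step is to split a modular flow into a left and a right half. When the central charge vanishes, the crossed product by the two halves is semifinite, and can be used as an ancilla that cuts the chain.
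\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A bosonic topological order in 2+1D is expected to be determined by a unitary modular tensor category $\cB$ of anyons and a chiral central charge $c_-$ \cite{Kit}. According to topological holography, it should also be determined by the algebra of local operators at a boundary \cite{CW,JNPW}. Together these expectations predict a classification of one-dimensional quasi-local algebras: for a suitable notion of equivalence, the pair $(\cB,c_-)$ should be a complete invariant. The category $\cB$ is visible in the boundary algebra as its category of DHR bimodules \cite{Jon}.

Bunner and Jones \cite{BJ} confirmed this prediction for fusion spin chains, the boundary algebras of string-net models. Their equivalence relation permits an infinite-dimensional ancilla at each site, followed by an isomorphism of bounded spread. They proposed extending the result to a much larger class of non-chiral quasi-local algebras.

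Any general classification must deal with algebras that have no anyons. These are the \emph{invertible} algebras, which are the tensor factors of ordinary chains. With finite-dimensional sites they are all trivial \cite{FH,Haah}. With infinite-dimensional sites, Jones, Sopenko and Thorngren \cite{JST} showed that they form a nonzero group $\Br(\Z)$, which is also the group of 2D invertible phases and of 2D quantum cellular automata in their setting. They conjectured that it is infinite cyclic, generated by the $E_8$ conformal net. Modular flow has since been used to attach a chiral central charge to invertible algebras, and to compute it for holomorphic conformal nets \cite{CMF}. Such invariants distinguish algebras. The difficulty lies in the converse, where one must produce a local tensor product decomposition of an arbitrary invertible algebra from the vanishing of one number. We know of no earlier result of this kind.

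In this paper we prove such a converse for a larger supply of ancilla. In addition to an oscillator, each site receives infinitely many qubits in the maximally mixed state, that is, a reservoir at infinite temperature. We call this \emph{tracial stabilization}. The reservoirs have trivial modular flow, and for this reason they leave the central charge intact. Reservoirs of type $\mathrm{III}_1$ would destroy it (Remark \ref{rem:III}).

\bigskip
\textbf{Main results.}
\medskip
\begin{enumerate}
\item Two invertible quasi-local algebras are equivalent after tracial stabilization if and only if they have the same chiral central charge. Every real value occurs.
\medskip
\item Two rational quasi-local algebras are equivalent after tracial stabilization if and only if they have the same anyons and the same chiral central charge. Every pair $(\cB,c_-)$ occurs.
\end{enumerate}

\bigskip
\textbf{Corollary.}
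\medskip
\begin{enumerate}[start=3]
\item Completely rational conformal nets are classified, in this sense, by their representation category and their Virasoro central charge.
\end{enumerate}
\bigskip

Our equivalence relation is coarser than that of \cite{BJ,JST}, and we do not prove the conjecture of \cite{JST} in its original form. We show that an element of $\Br(\Z)$ has central charge zero exactly when maximally mixed ancilla trivialize it. We leave open whether such an element must already be zero. Our class of algebras is also larger, since it allows reservoirs in the algebras themselves. This is why $c_-$ is not constrained modulo $8$ by $\cB$.

Several ingredients have earlier sources. The relation between modular flow and $c_-$ goes back to \cite{KSKA}. Our invariant is in the spirit of \cite{CMF}, although we construct it from scratch in a form suited to the converse. Crossing by a modular flow to obtain a semifinite algebra is Takesaki's construction \cite{Tak}. The use of flips to locate tensor factors is due to Isono and Marrakchi \cite{IM}, and Lemma \ref{lem:half} is the Eilenberg swindle familiar from \cite{Haah,JST}. The models with prescribed anyons are a version of the multi-sided subfactors of \cite{EW}.

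\subsection{Mathematical formulation}

Let $R$ be the hyperfinite $\mathrm{II}_1$ factor, which is generated by infinitely many maximally mixed qubits, and let $R_{0,1}=R\otimes B(\ell^2)$. We replace the algebra $\mathcal L^\infty=\bigotimes_\Z B(\ell^2)$ of \cite{BJ} by
\[
\cR:=\bigotimes\nolimits_\Z R_{0,1}.
\]
The tracial stabilization of a quasi-local algebra $A$ is $A^\tau:=A\otimes\cR$. We write $A\sim B$ if $A^\tau$ and $B^\tau$ are bounded spread isomorphic. Stable equivalence in the sense of \cite{BJ} implies $A\sim B$.

We call $A$ \emph{invertible} if $A\otimes B$ is bounded spread isomorphic to $\cR$ for some $B$. The $\sim$-classes of invertible algebras form an abelian group $\Br^\tau(\Z)$, which receives a homomorphism from $\Br(\Z)$.

\begin{thm}(see Theorem \ref{thm:invertible})
The chiral central charge is an isomorphism $c_-:\Br^\tau(\Z)\to\R$.
\end{thm}

A thin strip of a 2D system has two boundaries, and as a whole it is an ordinary chain. Accordingly we call $A$ \emph{rational} if, for some $A'$, a Lagrangian extension of $A\otimes A'$ is equivalent to $\cR$ (Definition \ref{def:rational}). We write $\DHR_0$ for the category of dualizable DHR bimodules.

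\begin{thm}(see Theorem \ref{thm:rational})
The assignment $A\mapsto(\DHR_0(A^\tau),c_-(A))$ is a bijection from $\sim$-classes of rational quasi-local algebras to pairs consisting of an equivalence class of unitary modular tensor categories and a real number.
\end{thm}

The last statement justifies the name of the invariant.

\begin{thm}(see Theorem \ref{thm:conformal})
A completely rational conformal net $\mathcal A$ of central charge $c$ defines a rational quasi-local algebra with invariants $(\Rep(\mathcal A),c)$.
\end{thm}

\section{Operator algebras on the 1D lattice}

\subsection{Quasi-local algebras}

All von Neumann algebras have separable predual, and $\otimes$ is their spatial tensor product. We write $I^{+r}$ for the $r$-neighborhood of an interval $I$.

\begin{defn}
A quasi-local algebra is a unital $*$-algebra $A=\bigcup_I A_I$, where $I$ runs over the finite intervals of $\Z$, each $A_I$ is a von Neumann algebra, $A_\varnothing=\C$, the inclusions $A_I\subseteq A_J$ for $I\subseteq J$ are normal, and $[A_I,A_J]=0$ for disjoint $I,J$. A $*$-isomorphism has spread $r$ if it and its inverse map the algebra of each $I$ normally into the algebra of $I^{+r}$. We write $A\cong B$ if there is an isomorphism of some finite spread.
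\end{defn}

Norm completion recovers the C*-algebras of \cite{BJ}, and will play no role. Tensor products are defined by $(A\otimes B)_I=A_I\otimes B_I$. We write $A_{\le x}$, $A_{\ge x}$ and $A_{I^c}$ for the algebras generated by intervals in the indicated regions. If a construction only gives commutation beyond a fixed distance, we shrink all intervals by that distance without comment.

\subsection{Tools from modular theory}

A \emph{flow} is a continuous action of $\R$, and weights are faithful, normal and semifinite. For automorphisms we write $g\equiv h$ if $gh^{-1}$ is inner. Let $K$ be the injective $\mathrm{III}_1$ factor, let $\phi$ be a faithful normal state on $K$, and put $\sigma=\sigma^\phi$. We use the following standard facts; see \cite{Tak} where no other reference is given.

\begin{enumerate}[label=(F\arabic*)]
\item Intersections and relative commutants of tensor products are computed factor by factor. If $M$ is a factor, every von Neumann algebra between $M\otimes1$ and $M\otimes N$ has the form $M\otimes N_0$ \cite{GK}. For automorphisms of factors, $g\otimes h$ is inner only if $g$ and $h$ are.
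\item The modular automorphism $\sigma_t^\psi$ of a factor $M$ is independent of $\psi$ up to $\equiv$. We denote any choice by $\sigma^M_t$. The factor is semifinite if and only if this flow is inner. A flow $\gamma$ with $\gamma_t\equiv\sigma^M_t$ for all $t$ is the modular flow of a weight, which is unique up to a scalar. This is Connes' converse cocycle theorem, combined with the case $n=2$ of the vanishing of Borel cohomology $H^n(\R,U(1))$ for $n\ge2$ \cite{Wig}.
\item If $S$ is an injective semifinite factor, then $S\otimes R_{0,1}\cong R_{0,1}$ \cite{Con}.
\item We have $K\rtimes_\sigma\R\cong R_{0,1}$, and $K$ has trivial relative commutant in it. The dual flow $\theta_p(\lambda(s))=e^{-ips}\lambda(s)$ scales the trace by $e^{-p}$.
\end{enumerate}

The next lemma is a form of an observation in \cite{IM}.

\begin{lem}\label{lem:flip}
Let $M,N$ be infinite factors and $T=M\otimes N$. Let $f$ be the automorphism of $T\otimes T$ that exchanges the two copies of $N$ and fixes those of $M$. If an automorphism $g$ of $T$ satisfies $f(g\otimes g)f\equiv g\otimes g$, then $g\equiv g_1\otimes g_2$ for some automorphisms $g_1$ of $M$ and $g_2$ of $N$.
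\end{lem}

\begin{proof}
Let $H$ be the $T$-bimodule $L^2(T)$ with left action twisted by $g$. Let $\mathcal M$ be generated by the left and right actions of $M$, and define $\mathcal N$ likewise. These algebras commute and generate $B(H)$. The hypothesis provides a unitary on $H\otimes H$ that implements $f$ on both the left and the right action. It conjugates $mn\otimes1$ to $m\otimes n$ for $m\in\mathcal M$ and $n\in\mathcal N$. Thus $B(H)\cong\mathcal M\otimes\mathcal N$, and both algebras are type I factors.

It follows that $H=H_1\otimes H_2$ for an $M$-bimodule $H_1$ and an $N$-bimodule $H_2$. The left and right actions on $H$ are each other's commutants, so the same is true on $H_1$ and $H_2$. Over an infinite factor, a bimodule with this property comes from an automorphism.
\end{proof}

\section{Tracial stabilization}

Since $R_{0,1}\otimes R_{0,1}\cong R_{0,1}$, we have $\cR\otimes\cR\cong\cR$ with spread zero. By (F3), placing injective semifinite factors at any collection of sites does not change the $\sim$-class of a quasi-local algebra. We call $A$ \emph{trivial} if $A\sim\C$.

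\begin{lem}\label{lem:half}
Let $X$ be invertible, and suppose $X_I=\C$ for all $I$ contained in some half-line. Then $X$ is trivial.
\end{lem}

\begin{proof}
By reflection we may assume that the half-line extends to $-\infty$. Identify $X\otimes Y$ with $\cR$. For $b$ sufficiently negative we have $\cR_{\le b}\subseteq Y$. Put $Y^+_I=Y_I\cap\cR_{>b}$. Taking the commutant of $\cR_{\le b}$ and using (F1) gives $X\otimes Y^+\cong\cR_{>b}$. The algebra $Y^+$ also vanishes on a left half-line.

Let $\Sigma X$ be the tensor product of the translates of $X$ by $0,1,2,\dots$. Only finitely many of them contribute to each interval. The product $\Sigma X\otimes\Sigma Y^+$ is isomorphic to a chain with sites $R_{0,1}$ or $\C$, so $\Sigma X$ is invertible. Translation by one site gives $\Sigma X\cong X\otimes\Sigma X$. Hence $[X]=0$ in $\Br^\tau(\Z)$.
\end{proof}

\subsection{Completions of invertible algebras}

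To use modular theory we need a von Neumann algebra containing all of $A$. Choose an isomorphism $A\otimes A'\cong\cR$ and a product of faithful normal states on the sites of $\cR$. The weak closure $\bar A$ of $A$ in the GNS representation is called a \emph{completion} of $A$. It is a factor, since together with the commuting algebra $A'$ it generates a factor. We write $\bar A_{\le x}$ and $\bar A_{\ge x}$ for the closures of the half-line algebras.

\begin{lem}\label{lem:completion}
Identify $A\otimes B$ with $\cR$ by an isomorphism of spread $r$. Let $\bar A,\bar B$ be any completions and put $T=\bar A\otimes\bar B$. Let $P_x$ and $Q_x$ be the closures in $T$ of $\cR_{\le x}$ and $\cR_{>x}$. Then:
\begin{enumerate}
\item $\bar A$ and $\bar B$ are injective;
\item $T=P_x\otimes\cR_{(x,y]}\otimes Q_y$ for all $x\le y$;
\item the commutant of $A_{I^c}$ in $\bar A$ is contained in $A_{I^{+2r}}$.
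\end{enumerate}
\end{lem}

\begin{proof}
(1) The factor $T$ is the closure of an increasing union of injective factors. It is therefore injective, and so are its tensor factors.

(2) It suffices to treat $x=y$. By construction $T$ is a completion of $\cR$, coming from an isomorphism $\cR\otimes Z\cong\cR$. Use this isomorphism to regard $\cD=(\cR\otimes Z)\otimes\cR$ as a tensor product over sites, and close it in a product state extending the one defining $T$. Let $g$ exchange the first and last copies of $\cR$ in $\cD$, and let $s$ be its spread. By (F1),
\[
g(\cD_{\le x})''=\bar\cD_{\le x-s}\otimes C_1,\qquad g(\cD_{>x})''=C_2\otimes\bar\cD_{>x+s},
\]
where $C_1,C_2\subseteq\cD_{(x-s,x+s]}$. Both $C_i$ lie in $g(\cD_J)$ for a finite interval $J$. Since $C_1$ commutes with $g(\cD_{>x})$, it lies in $g(\cD_{J\cap(-\infty,x]})$. Likewise $C_2\subseteq g(\cD_{J\cap(x,\infty)})$. So $C_1$ and $C_2$ generate their tensor product, and hence so do the two displayed algebras. These contain $P_x$ and $Q_x$ respectively.

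(3) If $a$ commutes with $A_{I^c}$, then $a\otimes1$ commutes with all sites of $\cR$ outside $I^{+r}$. By (2) it lies in $\cR_{I^{+r}}\subseteq A_{I^{+2r}}\otimes\bar B$.
\end{proof}

\section{Stable equivalence for invertible algebras}

\subsection{The chiral central charge}

Let $A$ be invertible. For a subfactor $M$ of a completion $\bar A$, put $M_{\le x}=M\cap\bar A_{\le x}$ and $M_{\ge x}=M\cap\bar A_{\ge x}$.

\begin{defn}
A modular splitting of $A$ of width $a$ consists of such a subfactor $M$, a weight $\psi$ on $M$, and commuting flows $\alpha,\beta$ on $M$, such that
\begin{enumerate}
\item $A_{[-2a,2a]}\subseteq M=M_{\le a}\vee M_{\ge-a}$;
\item $\alpha$ fixes $M_{\ge-a}$ pointwise, and $\beta$ fixes $M_{\le a}$ pointwise;
\item $\sigma_t^\psi=\alpha_t\beta_t$.
\end{enumerate}
\end{defn}

Since $\alpha_s$ commutes with $\sigma^\psi$, the weights $\psi\circ\alpha_s$ and $\psi$ have the same modular flow. By (F2) they are proportional, so there is a real number $\kappa$ with
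\[
\psi\circ\alpha_s=e^{-\kappa s}\psi .
\]
We call $\kappa$ the \emph{rate} of the splitting. One may think of it as the energy current carried by the modular flow.

\begin{thm}\label{thm:splitting}
Suppose $A\otimes B\cong\cR$ with spread $r\ge1$, and that $A$ and $B$ are tracial stabilizations. For every $a\ge r$, any completion $N=\bar B$ carries a modular splitting of width $a$.
\end{thm}

\begin{proof}
Let $M=\bar A$, and use the notation of Lemma \ref{lem:completion}. The factors $M$ and $N$ are infinite. From $T=P_0\vee Q_0$ we get $N=N_{\le r}\vee N_{\ge-r}$, which gives condition (1).

\emph{Step 1: the modular flow of a half-line is a product.} Let $g_t=\sigma^{P_x}_t\otimes\id_{Q_x}$. The sites of $\cR$ are semifinite, so $g_t$ is independent of $x$ up to $\equiv$. Let $f$ be as in Lemma \ref{lem:flip}, and write $\hat P_x=P_x\otimes P_x$ and $\hat Q_x=Q_x\otimes Q_x$. On $\cR\otimes\cR$ the flip $f$ has spread $2r$. So by (F1),
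\[
f(\hat P_0)=\hat P_{-2r}\otimes C_1,\qquad f(\hat Q_0)=C_2\otimes\hat Q_{2r},
\]
with $C_1\otimes C_2=(\cR\otimes\cR)_{(-2r,2r]}$. In particular $C_1$ is semifinite. The automorphism $f(g_t\otimes g_t)f$ is a modular automorphism of $f(\hat P_0)$ tensored with the identity of $f(\hat Q_0)$, up to $\equiv$. Hence it is equivalent to $\sigma_t^{\hat P_{-2r}}\otimes\id\equiv g_t\otimes g_t$. Lemma \ref{lem:flip} gives $g_t\equiv\alpha_t'\otimes\alpha_t$ on $M\otimes N$.

\emph{Step 2: localization.} Put $N_+=N_{\ge-a-1}$, and choose $x$ so negative that $N_+\subseteq Q_x$. Then $g_t$ fixes $N_+$. Thus the inclusion $\iota:N_+\to N$ and the map $\alpha_t\iota$ become unitarily conjugate in $M\otimes N\subseteq B(L^2M)\otimes N$. In other words, their infinite amplifications are equivalent. The relative commutant of $N_+$ contains the ancilla at site $-a-2$, so it is properly infinite. Each of the two maps is therefore equivalent to its infinite amplification, and they are conjugate in $N$. After an inner perturbation, $\alpha_t$ fixes $N_+$.

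\emph{Step 3: the group law.} Consider the pairs $(u,t)$ in the Polish group $U(T)\rtimes_g\R$ for which $\Ad(u)g_t$ preserves $N$ and fixes $N_+$. They form a closed subgroup, which maps onto $\R$ by Step 2. A Borel section makes $t\mapsto\alpha_t$ Borel. By (F1),
\[
\alpha_s\alpha_t=\Ad(w(s,t))\,\alpha_{s+t}
\]
for a Borel family of unitaries $w(s,t)\in N_+'\cap N$. As $H^3(\R,U(1))=0$, we can adjust their phases so that $\alpha_s(w(t,z))w(s,t+z)=w(s,t)w(s+t,z)$.

We remove $w$ by the usual stabilization trick \cite{Sut}. The ancilla at site $-a-1$ contains a copy $F$ of $B(L^2\R)$, which is fixed by $\alpha_t$ and commutes with $w$. Define unitaries in $(F'\cap N)\otimes F=N$ by
\[
(v_t\xi)(y)=w(t,y-t)^*\,\xi(y-t).
\]
They commute with $N_{\ge-a}$ and satisfy $v_s\alpha_s(v_t)w(s,t)=v_{s+t}$. Replace $\alpha_t$ by $\Ad(v_t)\alpha_t$. This is a Borel homomorphism, hence a flow, and it fixes $N_{\ge-a}$.

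\emph{Step 4: the weight.} In the same way we obtain a flow $\beta$ fixing $N_{\le a}$, with $\id_{P_0}\otimes\sigma_t^{Q_0}\equiv\beta'_t\otimes\beta_t$. The flow $\id_M\otimes\alpha$ fixes $Q_0$, so it acts only on the tensor factor $P_0$. Likewise $\id_M\otimes\beta$ acts only on $Q_0$. Hence $\alpha$ and $\beta$ commute. Finally,
\[
\sigma_t^M\otimes\sigma^N_t\equiv\sigma_t^{P_0}\otimes\sigma_t^{Q_0}\equiv\alpha_t'\beta_t'\otimes\alpha_t\beta_t .
\]
So $\alpha_t\beta_t\equiv\sigma_t^N$ by (F1), and (F2) provides $\psi$.
\end{proof}

\begin{lem}\label{lem:reciprocity}
Suppose $A\otimes B\cong\cR$ with spread $r$. Then modular splittings of $A$ and of $B$ of a common width $a\ge2r$ have opposite rates.
\end{lem}

\begin{proof}
Denote them by $(M,\psi',\alpha',\beta')$ and $(N,\psi,\alpha,\beta)$. Inside $T=\bar A\otimes\bar B$, put $P=(M\otimes N)\cap P_0$ and $Q=(M\otimes N)\cap Q_0$. We claim that $M\otimes N=P\otimes Q$. Condition (1) gives $\cR_{[-a-r,a+r]}\subseteq M\otimes N$. Since $M_{\le a}\otimes N_{\le a}\subseteq P_0\otimes\cR_{[1,a+r]}$, (F1) gives
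\[
(M_{\le a}\otimes N_{\le a})\vee\cR_{[1,a+r]}\subseteq P\otimes\cR_{[1,a+r]}\subseteq P\otimes Q .
\]
The same argument applies to $M_{\ge-a}\otimes N_{\ge-a}$, and the claim follows.

We have $Q\subseteq M_{\ge-a}\otimes N_{\ge-a}$, so $\alpha'\otimes\alpha=\delta^1\otimes\id_Q$ for a flow $\delta^1$ on $P$. Likewise $\beta'\otimes\beta=\id_P\otimes\delta^2$. Thus $\psi'\otimes\psi$ has modular flow $\delta^1\otimes\delta^2$. By (F1) and (F2), each $\delta^i$ is the modular flow of a weight $\chi_i$, and $\psi'\otimes\psi$ is proportional to $\chi_1\otimes\chi_2$. This weight is invariant under $\delta^1\otimes\id$, so the two rates sum to zero.
\end{proof}

Let $A\otimes B\cong\cR$ with spread $r\ge1$. The same spread works after stabilizing either algebra. The splittings of $B^\tau$ from Theorem \ref{thm:splitting} with $a\ge2r$ also have width $2r$. Comparing them with one splitting of $A^\tau$ shows that they all have the same rate. Comparing in the other direction shows that all splittings of $A$ or $A^\tau$ of width at least $2r$ have a common rate $\kappa(A)$.

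\begin{defn}
The chiral central charge of an invertible algebra is $c_-(A)=\frac{12}{\pi}\kappa(A)$.
\end{defn}

Equivalent algebras have a common inverse, so they have the same central charge by Lemma \ref{lem:reciprocity}. A tensor product of splittings is a splitting, and the rates add. Hence $c_-:\Br^\tau(\Z)\to\R$ is a homomorphism.

\subsection{Factorization when the central charge vanishes}

\begin{thm}\label{thm:vanishing}
An invertible quasi-local algebra with $c_-=0$ is trivial.
\end{thm}

\begin{proof}
We may assume that $A$ and its inverse $B$ are as in Theorem \ref{thm:splitting}. Write $M=\bar A$, $N=\bar B$ and $M\otimes N=P\otimes Q$, where $P=P_0$ and $Q=Q_0$. Take a splitting $(N,\psi,\alpha,\beta)$ of width $2r$. Its rate is zero, so both $\alpha$ and $\beta$ preserve $\psi$. As in Step 4 above, $\id_M\otimes\alpha_s\beta_t=\delta^1_s\otimes\delta_t^2$ on $P\otimes Q$.

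\emph{Step 1: the ancilla.} Define
\[
S=(K\otimes N\otimes K)\rtimes_\gamma\R^2,\qquad\gamma_{s,t}=\sigma_s\otimes\alpha_s\beta_t\otimes\sigma_t .
\]
Regrouping the tensor factors gives
\begin{equation}\label{eq:cut}
M\otimes S=\tilde P\otimes\tilde Q,\qquad\tilde P=(K\otimes P)\rtimes_{\sigma\otimes\delta^1}\R,\qquad\tilde Q=(Q\otimes K)\rtimes_{\delta^2\otimes\sigma}\R .
\end{equation}

The algebra $\tilde P$ embeds in $(K\rtimes\R)\otimes(P\rtimes\R)$, where it is fixed by the antidiagonal dual flow. By (F4), its elements commuting with $K$ lie in $1\otimes(P\rtimes\R)$. Being fixed by the dual flow, they lie in $P$. So $\tilde P$ is a factor. The same holds for $\tilde Q$, and hence for $S$. The factor $S$ is injective because $N$ is injective and $\R^2$ is amenable.

The weight $\phi\otimes\psi\otimes\phi$ is $\gamma$-invariant and has modular flow $\gamma_{t,t}$. The modular flow of its dual weight therefore acts as $\gamma_{t,t}$ on $K\otimes N\otimes K$ and fixes the unitaries $\lambda(s_1,s_2)$. It equals $\Ad\lambda(t,t)$, so $S$ is semifinite.

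Let $X$ be $A$ with one copy of $S$ added at the origin. By (F3), $X\sim A$.

\emph{Step 2: the cut is local.} Regard $X$ as a subalgebra of $M\otimes S$, and put $X^L_I=X_I\cap\tilde P$ and $X^R_I=X_I\cap\tilde Q$. We claim that
\[
X_I\subseteq X^L_{I^{+4r}}\otimes X^R_{I^{+4r}} .
\]
If $I\subseteq(-\infty,-r]$, then $X_I\subseteq P$. If $I\subseteq(r,\infty)$, then $X_I\subseteq Q$. Otherwise $J=I\cup[-r,r]$ is an interval contained in $I^{+2r}$. The parts $A_{<J}$ and $A_{>J}$ of $A_{J^c}$ lie in $P$ and $Q$ respectively, so \eqref{eq:cut} gives
\[
X_I\subseteq A_{J^c}'\cap(M\otimes S)=(A_{<J}'\cap\tilde P)\otimes(A_{>J}'\cap\tilde Q).
\]
By Lemma \ref{lem:completion}(3), the middle algebra lies in $A_{J^{+2r}}\otimes S=X_{J^{+2r}}$. So do its two tensor factors, which proves the claim.

Thus $X\cong X^L\otimes X^R$. Both factors are invertible, since $X$ is, and each vanishes on a half-line. Lemma \ref{lem:half} completes the proof.
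\end{proof}

\begin{remark}\label{rem:III}
Step 2 works for every invertible $A$ with $S=N$ and no crossed product. Since $N\otimes K\cong K$, allowing $K$ as an ancilla would make every invertible algebra trivial. The central charge is exactly the obstruction to making the cut with a semifinite ancilla.
\end{remark}

\subsection{Realizing every central charge}

We need the classification of Rokhlin actions. An action $\gamma$ of $\R^n$ is \emph{Rokhlin} if for each $p\in\R^n$ there is a centralizing sequence of unitaries $v_m$ with $\gamma_g(v_m)-e^{ip\cdot g}v_m\to0$ $*$-strongly, uniformly for $g$ in compact sets. This property passes to outer tensor products and to linear changes of coordinates.

\begin{enumerate}[label=(F\arabic*),start=5]
\item Two Rokhlin actions of $\R^n$ on $R_{0,1}$ that scale the trace by the same character are cocycle conjugate \cite{MT,Shi}. The flow $\theta$ of (F4) is Rokhlin, and the crossed product of a factor by a Rokhlin flow is a factor \cite{MT}.
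\end{enumerate}

Let $\rho_t=\bigotimes_m\Ad e^{ith_m}$ on $R=\bigotimes_mM_{m^3}(\C)$, where $h_m=\mathrm{diag}(j/m)_{j=1}^{m^3}$. The cyclic shifts by $\lfloor pm\rfloor$ in the $m$-th factors show that $\rho$ is Rokhlin. Its dual flow $\hat\rho$ on $R\rtimes_\rho\R\cong R_{0,1}$ preserves the trace. The unitaries $\lambda(p)\prod_{l\le m}e^{-iph_l}$ show that $\hat\rho$ is also Rokhlin.

Fix $k\in\R$. On the link $(x,x+1)$ place a copy $K_x$ of $K$ and a one-parameter group $\lambda_x$ implementing $\sigma$ on it. Let different links commute, except that
\[
\lambda_{x+1}(t)\lambda_x(s)=e^{ikst}\lambda_x(s)\lambda_{x+1}(t).
\]
Let $E^k_I$ be the twisted crossed product $K^{\otimes n}\rtimes\R^n$ generated by the $n$ links inside $I$. This defines a quasi-local algebra $E^k$.

\begin{lem}
We have $E^k\otimes E^{-k}\sim\C$. In particular $E^k$ is invertible.
\end{lem}

\begin{proof}
We first record two cocycle conjugacies:
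\begin{align}
(K\otimes K,\ \sigma_{s+t}\otimes\sigma_{s-t})&\simeq(K\otimes R,\ \sigma_s\otimes\rho_t),\label{eq:a}\\
\theta_{p-2kt}\otimes\rho_t\otimes\theta_{q+2kt}&\simeq\theta_p\otimes\rho_t\otimes\theta_q.\label{eq:b}
\end{align}
The second concerns $\R^3$-actions and is immediate from (F5). For the first, the dual actions are $\theta_{(p+q)/2}\otimes\theta_{(p-q)/2}$ and $\theta_p\otimes\hat\rho_q$. These are cocycle conjugate by (F5). Takesaki duality gives \eqref{eq:a}, since the factors are infinite.

Mark the generators of $E^{-k}$ with primes, and put $\Lambda_x(s)=\lambda_x(s)\lambda_x'(s)$ and $\mu_x(t)=\lambda_x(t)\lambda_x'(-t)$. The $\Lambda$'s commute among themselves, as do the $\mu$'s. The only remaining commutators between them are
\[
\mu_x(t)\Lambda_{x\pm1}(s)\mu_x(t)^*=e^{\mp2ikst}\Lambda_{x\pm1}(s).
\]
Apply \eqref{eq:a} on every link. This multiplies $\Lambda_x$ and $\mu_x$ by unitaries in $K_x\otimes K_x'$, which does not affect these relations. The link now carries $K\otimes R$, with $\Lambda_x$ acting on $K$ and $\mu_x$ acting on $R$. Let $S_x=K\rtimes\R$ be generated by this copy of $K$ and $\Lambda_x$, and call the other factor $R_x$. Then $E^k\otimes E^{-k}$ is the crossed product of $\bigotimes_x(S_x\otimes R_x)$ by commuting flows $\mu_x$, where $\mu_x(t)$ acts as
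\[
\theta_{-2kt}\otimes\rho_t\otimes\theta_{2kt}\quad\text{on}\quad S_{x-1}\otimes R_x\otimes S_{x+1}.
\]

This is a tensor product of two chains. One consists of the $S_x$ with $x$ even and the $R_x,\mu_x$ with $x$ odd, and the other is its translate. In the first chain, the triples $S_{x-1}\otimes R_x\otimes S_{x+1}$ with $x\equiv1\pmod4$ are disjoint. Apply \eqref{eq:b} to each of them. This is an isomorphism of bounded spread, after which $\mu_x$ acts only on $R_x$, and $\mu_{x\pm2}$ act as before. The chain is now a tensor product of the blocks
\[
R_x\rtimes\R\quad\text{and}\quad(S_{x+1}\otimes R_{x+2}\otimes S_{x+3})\rtimes\R,\qquad x\equiv1\pmod 4.
\]
By \eqref{eq:b} again, each block is isomorphic to $R_{0,1}$.
\end{proof}

\begin{lem}\label{lem:rate}
We have $\kappa(E^k)=k$.
\end{lem}

\begin{proof}
Given $a$, let $I$ be a much longer interval centered at $0$. Number its links $1,\dots,n$ and put $M=E^k_I$. This algebra embeds in the tensor product of $(K\rtimes\R)^{\otimes n}$ with the twisted group algebra of $\R^n$, where it is fixed by the antidiagonal dual action. By (F4), $K^{\otimes n}$ has trivial relative commutant, so $M$ is a factor. It satisfies condition (1).

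Let $\theta^x$ be the flow on $E^k$ that multiplies $\lambda_x(s)$ by $e^{-ips}$ at time $p$ and fixes the other generators. The dual weight $\tilde\phi$ of $\phi^{\otimes n}$ is invariant under all $\theta^x$. Its modular flow is $\sigma^{\otimes n}$ on $K^{\otimes n}$ and fixes the $\lambda_x$. Choose a one-parameter group $h^{it}$ proportional to $\lambda_1(t)\cdots\lambda_n(t)$, and put $\psi=\tilde\phi(h^{-1}\,\cdot\,)$. Then $\sigma_t^\psi=\Ad(h^{-it})\sigma_t^{\tilde\phi}$ fixes $K^{\otimes n}$. On $\lambda_x$ the phases from its two neighbors cancel unless $x=1$ or $x=n$. Hence
\[
\sigma_t^\psi=\theta^1_{kt}\,\theta^n_{-kt},\qquad\psi\circ\theta_p^1=e^{-p}\psi .
\]
By Lemma \ref{lem:completion}(3), $M_{\ge-a}$ lies in the algebra of a fixed neighborhood of $[-a,\max I]$, so $\theta^1$ fixes it. Likewise $\theta^n$ fixes $M_{\le a}$. Thus $\alpha_t=\theta^1_{kt}$ and $\beta_t=\theta^n_{-kt}$ give a splitting of width $a$ and rate $k$.
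\end{proof}

Theorem \ref{thm:vanishing} and Lemma \ref{lem:rate} give our first main result.

\begin{thm}\label{thm:invertible}
The homomorphism $c_-:\Br^\tau(\Z)\to\R$ is an isomorphism.
\end{thm}

\section{Classification results}

\subsection{Rational quasi-local algebras}

From now on quasi-local algebras have trivial center and satisfy weak Haag duality: for some $r$, the commutant of $A_{I^c}$ in $A$ lies in $A_{I^{+r}}$ for all $I$. Since we work with local operators, this passes to tensor products and tensor factors by (F1). All categories and functors are unitary. We recall three facts about the braided category $\DHR_0(A)$ of dualizable DHR bimodules \cite{Jon,EJ,BJ}.

\begin{enumerate}[label=(D\arabic*)]
\item A connected commutative Q-system $L\in\DHR_0(A)$ defines a quasi-local algebra $A\rtimes L$. This construction respects bounded spread isomorphisms, and $(A\otimes B)\rtimes L\cong(A\rtimes L)\otimes B$.

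\item For a fusion category $\cC$, let $W$ be the sum of its simple objects and let $\fS_\cC$ be the fusion spin chain $I\mapsto\End(W^{\otimes I})$. The spaces $\cC(W^{\otimes I},W^{\otimes I}\otimes z)$ define an equivalence $F:\cZ(\cC)\to\DHR_0(\fS_\cC)$. If $L$ is Lagrangian, then $\fS_\cC\rtimes L$ is an anyon chain, so it is trivial \cite[Theorem 4.1]{BJ}. Every braided equivalence $\cZ(\cC)\simeq\cZ(\cD)$ is induced by an isomorphism $\fS_\cC^\tau\cong\fS_\cD^\tau$. Indeed it comes from a Morita equivalence \cite{ENO}, to which \cite[Theorem 4.1]{BJ} associates an isomorphism. The last diagram in the proof of \cite[Theorem 5.6]{BJ}, with its red strand labeled by any central object, identifies the corresponding bimodules.

\item For a stabilized algebra, each nonzero object of $\DHR_0$ is given by an endomorphism localized in any sufficiently long interval. Indeed, the Gram projection of a localized basis commutes with a nearby ancilla, so it is properly infinite. It is full because the unit is a summand of the product of the object with its dual, localized next to it. So it is locally equivalent to $1$.
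\end{enumerate}

\begin{defn}\label{def:rational}
A quasi-local algebra $A$ is rational if there are a quasi-local algebra $A'$, modular full subcategories $\cB\subseteq\DHR_0(A^\tau)$ and $\cB'\subseteq\DHR_0(A')$, and a Lagrangian algebra $L\in\cB\boxtimes\cB'$, such that $(A^\tau\otimes A')\rtimes L$ is trivial.
\end{defn}

Invertible algebras are rational with $L=\mathbf 1$, and fusion spin chains are rational with $A'=\C$. The next lemma follows the argument of \cite[Theorem 5.2]{BJ}.

\begin{lem}\label{lem:sectors}
In Definition \ref{def:rational}, $\cB=\DHR_0(A^\tau)$.
\end{lem}

\begin{proof}
First, $\DHR_0(\cR)$ is trivial. For let $\eta$ be an endomorphism localized in $I$, and let $u$ be a unitary transporting it to a disjoint interval. Then $u\eta(a)=au$ for $a\in\cR_I$. Slicing $u$ over the sites outside $I$ gives a nonzero intertwiner from $\eta$ to the identity.

Put $X=A^\tau\otimes A'$ and $\cZ=\cB\boxtimes\cB'$, so that $X\rtimes L\cong\cR$. It suffices to show that every simple $Y\in\DHR_0(X)$ lies in $\cZ$. Encircling $Y$ defines a character of the fusion ring of $\cZ$. By modularity it is the character of a simple $z\in\cZ$. Then $\bar z\otimes Y$ has a simple summand $Y_0$ centralizing $\cZ$, as in \cite{Mug} and \cite[Lemma 5.1]{BJ}. The free $L$-module on $Y_0$ is local, so it defines a DHR bimodule of $X\rtimes L$. This bimodule is a sum of trivial ones, so $\Hom(Y_0,L)\ne0$. Thus $Y_0\in\cZ$, and $Y$ is a summand of $z\otimes Y_0\in\cZ$.
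\end{proof}

\subsection{A tracial model for every modular category}

Every fusion category has a fully faithful representation by bimodules of $R_{0,1}$, and it is unique up to conjugacy. This is a consequence of Popa's classification of subfactors \cite{Pop}; see \cite{HP}. Fix such a representation $b\mapsto H_b$ of a modular category $\cB$.

For an interval $I$, the braiding makes the ordered tensor product $t_I:\cB^{\boxtimes I}\to\cB$ a tensor functor. Applying $H^{\otimes I}$ to its right adjoint $t_I^R$ gives the $R_{0,1}^{\otimes I}$-bimodules
\[
G_I(c)=\bigoplus_{b_1,\dots,b_n\ \mathrm{simple}}H_{b_1}\otimes\dots\otimes H_{b_n}\otimes\cB(b_1\otimes\dots\otimes b_n,c).
\]
There are products $G_I(c)\times G_I(d)\to G_I(c\otimes d)$, given by multiplying site by site and shuffling the strands with the braiding. Padding with units gives inclusions $G_I\subseteq G_J$. For a connected Q-system $L$, the space $G_I(L)$ is the factor obtained by realizing the Q-system $t_I^R(L)$ \cite{CHJP}. We put
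\[
(\fT_\cB)_I=G_I(\mathbf 1).
\]

A morphism to $\mathbf 1$ slides through any braiding, so algebras of disjoint intervals commute. An element commuting with $R_{0,1}$ at site $x$ has $b_x=\mathbf 1$, which gives Haag duality and trivial center.

Let $c^{(x)}$ denote $c$ placed in the $x$-th factor. Then $t_I^R(c)\cong c^{(x)}\otimes t_I^R(\mathbf 1)$ for every $x\in I$. So $G(c)=\bigcup_IG_I(c)$ has a basis in the copy of $H_c$ at any site, and $G:\cB\to\DHR_0(\fT_\cB)$ is a tensor functor. Exchanging two such bases at different sites produces the crossing used in the shuffle. We choose that crossing so that $G$ is braided. It is fully faithful, because $G(c)$ has no nonzero central vector for simple $c\ne\mathbf 1$. By uniqueness of the representation, $\fT_\cB\otimes\fT_{\cB'}\cong\fT_{\cB\boxtimes\cB'}$.

\begin{lem}\label{lem:tracial}
If $L$ is a Lagrangian algebra in a modular category $\cZ$, then $\fT_\cZ\rtimes L$ is trivial. Consequently $\fT_\cB$ is rational for every $\cB$.
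\end{lem}

\begin{proof}
The local algebras of the extension are the $G_I(L)$. Write $\cZ=\cZ(\cC)$, where $\cC$ is the category of $L$-modules. The dual of $\cZ$ with respect to $\cC$ is $\cC\boxtimes\cC^{\mathrm{mp}}$, acting on $\cC$ by left and right multiplication \cite{EGNO}. It is represented fully faithfully by bimodules of the one-site factor $G_{\{x\}}(L)\cong R_{0,1}$. By uniqueness,
\[
G_{\{x\}}(L)=R^l_x\otimes R^r_x,
\]
where both factors are copies of $R_{0,1}$, and the left and right copies of $\cC$ act on them separately.

The Q-system $t_I^R(L)$ is the internal endomorphism algebra of $\mathbf 1$ in the $\cZ^{\boxtimes I}$-module category $\cC=\cC\boxtimes_\cC\dots\boxtimes_\cC\cC$. This relative tensor product is the category of modules in $\cC^{\boxtimes I}$ over $\bigotimes_x\Delta_x$. Here $\Delta_x=\bigoplus_cc\boxtimes\bar c$ is the canonical Q-system, acting on the right of the $x$-th factor and on the left of the next one. The object $\mathbf 1$ is the free module. So as an extension of $L^{\boxtimes I}$, the Q-system $t_I^R(L)$ is $\bigotimes_x\Delta_x$. For $I=[m,n]$ we obtain
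\[
G_I(L)=R_m^l\otimes D_m\otimes\dots\otimes D_{n-1}\otimes R_n^r,\qquad D_x=(R_x^r\otimes R^l_{x+1})\rtimes\Delta_x\cong R_{0,1}.
\]
The subalgebra $D_x$ is the relative commutant of $R^l_x\otimes R^r_{x+1}$ in $G_{[x,x+1]}(L)$, so it does not depend on $I$. Hence $\fT_\cZ\rtimes L\cong\bigotimes_xD_x\cong\cR$. For the last assertion take $\cZ=\cB\boxtimes\cB^{\rev}$.
\end{proof}

\subsection{Splitting off the anyons}

\begin{lem}\label{lem:factor}
Let $\cB$ be modular. Suppose $\fS_\cB\sim Y_-\otimes Y_+$, where $\cB^{\rev}\subseteq\DHR_0(Y_-)$ and $\cB\subseteq\DHR_0(Y_+)$. If $\cB\subseteq\DHR_0(X^\tau)$, then $X\sim C\otimes Y_+$ for some quasi-local algebra $C$.
\end{lem}

\begin{proof}
Assume $X$ is stabilized. We first show that $X$ is an extension of $X\otimes\fS_\cB$. Divide $\Z$ into long blocks of equal length, and regard the blocks as sites. By (D3), choose endomorphisms $\eta_j\cong W$ localized in the middle third of block $j$. They commute. Put $\eta_I=\prod_{j\in I}\eta_j$ and $\eta=\lim_I\eta_I$. By weak Haag duality, the algebras $\End(\eta_I)$ lie in $X_I$. They form a copy of $\fS_\cB$ that commutes with $\eta(X)$.

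For simple $b\in\cB$, choose a representative $\eta_b$ localized in the middle third of a block of $I$, and let $V_I(b)=\Hom(\eta_I,\eta_I\eta_b)\subseteq X_I$. Its elements satisfy $\xi\,\eta(a)=\eta(\eta_b(a))\,\xi$ for $a\in X$. Identify $V_I(b)$ with $\cB(W^{\otimes I},W^{\otimes I}\otimes b)$. Then the inclusion $V_I(b)\subseteq V_J(b)$ braids $b$ past the strands added on the right, and the operator product is the tensorator of $F$. So $\bigcup_IV_I(b)=F(b)$, where $b$ is regarded as an object of one of the two canonical factors of $\cZ(\cB)$. Call this factor $\cB_-$.

Choose a conjugate $\bar\eta_I$ localized like $\eta_I$, and solutions $e\in\Hom(\id,\eta_I\bar\eta_I)$ and $\bar e\in\Hom(\id,\bar\eta_I\eta_I)$ of the conjugate equations. The map $y\mapsto\eta_I(y)e$ is a bijection of $X$, with inverse $a\mapsto\bar e^*\bar\eta_I(a)$. Decompose $\bar\eta_I\eta_I$ using isometries $s\in\Hom(\eta_b,\bar\eta_I\eta_I)$. Then every $a\in X_I$ has a unique expansion
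\[
a=\sum_s\eta(y_s)\,\xi_s,\qquad y_s=\bar e^*\bar\eta_I(a)s,\qquad\xi_s=\eta_I(s^*)e .
\]
The $\xi_s$ are bases of the spaces $V_I(b)$ by Frobenius reciprocity. The $y_s$ lie in a fixed neighborhood of $I$, on which $\eta=\eta_I$. Thus, with bounded spread,
\[
X\cong(X\otimes\fS_\cB)\rtimes\Gamma,
\]
where $\Gamma=\bigoplus_b\bar b\boxtimes F(b)\in\cB\boxtimes\cB_-$ is the Longo--Rehren Q-system \cite{LR}. It is commutative because $X$ is local. Hence $\cB_-\simeq\cB^{\rev}$.

By Lemma \ref{lem:sectors}, $\DHR_0(\fS_\cB^\tau)=\cZ(\cB)$. Counting simple objects shows that it is the product of the subcategories coming from $Y_-$ and $Y_+$. By (D2) we may compose with an automorphism of $\fS_\cB^\tau$ so that the first of these is $\cB_-$. Then (D1) gives $X\sim\big((X\otimes Y_-)\rtimes\Gamma\big)\otimes Y_+$.
\end{proof}

\begin{thm}\label{thm:rational}
Let $A$ be rational and $\cB=\DHR_0(A^\tau)$. Then $\cB$ is modular, and
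\[
A\sim E^k\otimes\fT_\cB
\]
for a unique $k\in\R$. Put $c_-(A)=12k/\pi$. Then $(\cB,c_-(A))$ is a complete invariant of $A$ up to $\sim$, and every pair occurs.
\end{thm}

\begin{proof}
The category $\cB$ is modular by Lemma \ref{lem:sectors}. We use the following observation three times. Suppose $X\sim C\otimes Y$ is rational, and $\DHR_0(Y)$ contains a modular subcategory with as many simple objects as $\DHR_0(X^\tau)$. Then every object of $\DHR_0(X^\tau)$ comes from $Y$. So for every Lagrangian algebra $L$,
\begin{equation}\label{eq:count}
X^\tau\rtimes L\sim C\otimes(Y\rtimes L).
\end{equation}

\emph{Step 1: $\fT_{\cZ(\cC)}\sim\fS_\cC$ for every fusion category $\cC$.} Put $\cZ=\cZ(\cC)$. Its center is $\cZ^{\rev}\boxtimes\cZ$, so (D2) gives $\fS_\cZ\sim\fS_{\cC^{\mathrm{mp}}}\otimes\fS_\cC$. By Lemma \ref{lem:factor}, $\fT_\cZ\sim C\otimes\fS_\cC$ for some $C$. The Lagrangian extensions of $\fT_\cZ$ and $\fS_\cC$ are trivial by Lemma \ref{lem:tracial} and (D2). So $C$ is trivial by \eqref{eq:count}.

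\emph{Step 2: existence of $k$.} Taking $\cC=\cB$ in Step 1 gives $\fS_\cB\sim\fT_{\cB^{\rev}}\otimes\fT_\cB$. By Lemma \ref{lem:factor}, $A\sim C\otimes\fT_\cB$ for some $C$. With the data of Definition \ref{def:rational}, we likewise have $A'\sim C'\otimes\fT_{\cB'}$. By \eqref{eq:count}, the algebra $C\otimes C'\otimes(\fT_{\cB\boxtimes\cB'}\rtimes L)$ is trivial. So $C$ is invertible, and $C\sim E^k$ for some $k$ by Theorem \ref{thm:invertible}.

\emph{Step 3: uniqueness and range.} For any Lagrangian algebra $L\in\cB\boxtimes\cB^{\rev}$, equation \eqref{eq:count} and Lemma \ref{lem:tracial} give
\begin{equation}\label{eq:reduce}
(A^\tau\otimes\fT_{\cB^{\rev}})\rtimes L\sim E^k .
\end{equation}
So $k$ is determined by the class of $A$. Finally, each $E^k\otimes\fT_\cB$ is rational with $A'=E^{-k}\otimes\fT_{\cB^{\rev}}$, and its category is $\cB$ by Lemma \ref{lem:sectors}.
\end{proof}

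Step 1 locates the algebras of \cite{BJ} in this classification.

\begin{cor}
A rational quasi-local algebra is equivalent to a fusion spin chain if and only if its category of anyons is a Drinfeld center and $c_-=0$.
\end{cor}

\subsection{Conformal nets}

Let $\mathcal A$ be a diffeomorphism covariant conformal net. Restrict it to $\R$, oriented so that translations have positive generator, and put $A_{[m,n]}=\mathcal A((m-\frac12,n+\frac12))$.

\begin{thm}\label{thm:conformal}
If $\mathcal A$ is completely rational with central charge $c$, then $A$ is rational, $\DHR_0(A^\tau)\simeq\Rep(\mathcal A)$, and $c_-(A)=c$.
\end{thm}

\begin{proof}
The category $\Rep(\mathcal A)$ is modular \cite{KLM}. The Longo--Rehren extension of $A\otimes A^{\mathrm{op}}$ is bounded spread isomorphic to $\mathcal L^\infty$ \cite[Theorem E]{JST}. With Lemma \ref{lem:sectors}, this proves the first two assertions.

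Let $I$ be a long interval, and identify it with $(0,\infty)$ by a M\"obius map. Let $\omega$ be the vacuum state and $T$ the stress tensor. The modular flow of $\omega$ on $\mathcal A(I)$ is $\Ad e^{itT(f_0)}$, where $f_0(x)=-2\pi x$ \cite{GF}. Choose smooth functions $\chi_1,\chi_2$ with small disjoint supports, equal to $1$ near the left and right endpoints of $I$ respectively. Put
\[
\alpha_t=\Ad e^{itT(\chi_1f_0)},\qquad\beta_t=\Ad e^{itT(\chi_2f_0)},\qquad h=(\chi_1+\chi_2-1)f_0\,1_I .
\]
The vector field $h$ has compact support in $I$. The unitaries $w_t=e^{itT(f_0+h)}e^{-itT(f_0)}$ form a $\sigma^\omega$-cocycle in $\mathcal A(I)$. So there is a weight $\psi$ with $[D\psi:D\omega]_t=w_t$, and $\sigma^\psi_t=\alpha_t\beta_t$. Write $\psi\circ\alpha_s=e^{-\kappa s}\psi$.

For $\omega_s=\omega\circ\alpha_s^{-1}$, the chain rule gives $[D\omega_s:D\omega]_t=e^{i\kappa st}\alpha_s(w_t)^*w_t$. The vacuum and its images under diffeomorphisms are smooth vectors for $T$, so we may differentiate at $t=0$. Araki's relative entropy is therefore
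\[
S(\omega\|\omega_s)=i\frac{d}{dt}\Big|_{t=0}\omega([D\omega_s:D\omega]_t)=-\kappa s+\omega(\alpha_s(T(h))).
\]
This is nonnegative and vanishes at $s=0$, so its derivative vanishes there. The Schwarzian transformation law of $T$ now gives, with $u=\log x$,
\[
\kappa=-\frac c{24\pi}\int(\chi_1f_0)'''\,h\,dx=-\frac{\pi c}6\int(\partial_u^3\chi_1-\partial_u\chi_1)(\chi_1-1)\,du=\frac{\pi c}{12}.
\]

It remains to transfer this to the invertible algebra $(A\otimes\fT_{\cB^{\rev}})\rtimes L$ of \eqref{eq:reduce}. Its algebra $M$ over $I$ is generated by $M_0=\mathcal A(I)\otimes(\fT_{\cB^{\rev}})_I$ and a basis for $L$ localized at the origin. The inclusion $M_0\subseteq M$ has finite index. It is irreducible, by strong additivity of $\mathcal A$ and because $G_I(b)$ has no central vectors for simple $b\ne\mathbf 1$. Let $\mathcal E$ be its conditional expectation. Condition (1) of a splitting holds by additivity of $\mathcal A$, and because the bimodules $G(b)$ have bases at the origin.

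The unitaries defining $\alpha$ and $\beta$ are localized at the endpoints of $I$, so they commute with the basis for $L$. Hence these flows preserve $M$ and commute with $\mathcal E$. They satisfy condition (2) as in Lemma \ref{lem:rate}. The modular flow of $(\psi\otimes\mathrm{Tr})\circ\mathcal E$ agrees with $\alpha_t\beta_t$ on $M_0$. The automorphisms of $M$ fixing $M_0$ form a finite group, so by continuity the two flows agree on $M$. We obtain splittings of arbitrarily large width with rate $\pi c/12$.
\end{proof}

In particular the $E_8$ net has $c_-=8$. The conjecture of \cite{JST} is therefore equivalent to the statement that $\Br(\Z)\to\Br^\tau(\Z)\cong\R$ is injective with image $8\Z$. Injectivity is a question about ancilla alone.

\begin{quest}
Let $A$ be a tensor factor of $\mathcal L^\infty$ with $A\otimes\cR\cong\cR$. Is $A\otimes\mathcal L^\infty\cong\mathcal L^\infty$?
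\end{quest}

\begin{thebibliography}{99}
\bibitem{Kit} A. Kitaev, Anyons in an exactly solved model and beyond, \emph{Ann. Physics} 321 (2006).
\bibitem{CW} A. Chatterjee and X.-G. Wen, Symmetry as a shadow of topological order and a derivation of topological holographic principle, \emph{Phys. Rev. B} 107 (2023), 155136.
\bibitem{JNPW} C. Jones, P. Naaijkens, D. Penneys and D. Wallick, Local topological order and boundary algebras, arXiv:2307.12552.
\bibitem{Jon} C. Jones, DHR bimodules of quasi-local algebras and symmetric quantum cellular automata, \emph{Quantum Topol.} 15 (2024).
\bibitem{BJ} I. Bunner and C. Jones, Universal fusion category symmetries on tensor products of infinite-dimensional Hilbert spaces, arXiv:2605.21327.
\bibitem{FH} M. Freedman and M. B. Hastings, Classification of quantum cellular automata, \emph{Comm. Math. Phys.} 376 (2020).
\bibitem{Haah} J. Haah, Invertible subalgebras, \emph{Comm. Math. Phys.} 403 (2023).
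\bibitem{JST} C. Jones, N. Sopenko and R. Thorngren, Quantum cellular automata and invertible phases of matter, arXiv:2608.26456.
\bibitem{CMF} \emph{Chiral central charge from modular flow}, preprint, arXiv:2612.46932.
\bibitem{KSKA} I. H. Kim, B. Shi, K. Kato and V. V. Albert, Chiral central charge from a single bulk wave function, \emph{Phys. Rev. Lett.} 128 (2022), 176402.
\bibitem{Tak} M. Takesaki, \emph{Theory of Operator Algebras I--III}, Springer, 2002--2003.
\bibitem{IM} Y. Isono and A. Marrakchi, Tensor product decompositions and rigidity of full factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{EW} J. Erlijman and H. Wenzl, Subfactors from braided C* tensor categories, \emph{Pacific J. Math.} 231 (2007).
\bibitem{GK} L. Ge and R. Kadison, On tensor products of von Neumann algebras, \emph{Invent. Math.} 123 (1996).
\bibitem{Wig} D. Wigner, Algebraic cohomology of topological groups, \emph{Trans. Amer. Math. Soc.} 178 (1973).
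\bibitem{Con} A. Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976).
\bibitem{Sut} C. E. Sutherland, Cohomology and extensions of von Neumann algebras II, \emph{Publ. Res. Inst. Math. Sci.} 16 (1980).
\bibitem{MT} T. Masuda and R. Tomatsu, Rohlin flows on von Neumann algebras, \emph{Mem. Amer. Math. Soc.} 244 (2016).
\bibitem{Shi} K. Shimada, Locally compact separable abelian group actions on factors with the Rokhlin property, \emph{Publ. Res. Inst. Math. Sci.} 50 (2014).
\bibitem{EJ} D. E. Evans and C. Jones, An operator algebraic approach to fusion category symmetry on the lattice, arXiv:2507.05185.
\bibitem{ENO} P. Etingof, D. Nikshych and V. Ostrik, Fusion categories and homotopy theory, \emph{Quantum Topol.} 1 (2010).
\bibitem{Mug} M. M\"uger, On the structure of modular categories, \emph{Proc. London Math. Soc.} 87 (2003).
\bibitem{Pop} S. Popa, Classification of amenable subfactors of type II, \emph{Acta Math.} 172 (1994).
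\bibitem{HP} A. Henriques and D. Penneys, Representations of fusion categories and their commutants, \emph{Selecta Math.} 29 (2023).
\bibitem{CHJP} Q. Chen, R. Hern\'andez Palomares, C. Jones and D. Penneys, Q-system completion for C* 2-categories, \emph{J. Funct. Anal.} 283 (2022).
\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.
\bibitem{LR} R. Longo and K.-H. Rehren, Nets of subfactors, \emph{Rev. Math. Phys.} 7 (1995).
\bibitem{KLM} Y. Kawahigashi, R. Longo and M. M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, \emph{Comm. Math. Phys.} 219 (2001).
\bibitem{GF} F. Gabbiani and J. Fr\"ohlich, Operator algebras and conformal field theory, \emph{Comm. Math. Phys.} 155 (1993).
\end{thebibliography}

\end{document}
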